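\documentclass[12pt]{article}
\usepackage[all,cmtip]{xy}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Ex}{Example}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\it Proof:\ \ }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\git}{/\!\!/}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Spec}{\mathrm{Spec}\,}

\title{Conification of ALE spaces and\\ self-dual Einstein orbifolds with a Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

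\begin{abstract}
\noindent
We classify, up to finite coverings, the compact self-dual Einstein four-orbifolds of positive scalar curvature which admit a nonzero Killing field. Each of them is a cyclic cover of a quaternionic K\"ahler quotient of a quaternionic projective space, specified by a Dynkin diagram of type ADE, a weight and an integer. The reason is that its hyper-K\"ahler cone is a conification of one of Kronheimer's ALE spaces. The corresponding description holds for compact positive quaternionic K\"ahler $4n$-orbifolds with an isometric action of an $n$-torus. The known classification results require an $(n+1)$-torus. As applications, we determine all compact 3-Sasakian seven-manifolds with infinite automorphism group, and we show that for $n\ge 5$ a compact 3-Sasakian $(4n+3)$-manifold with an $n$-torus of automorphisms is toric.
\end{abstract}

\section*{Introduction}
A quaternionic K\"ahler orbifold $M^{4n}$ of positive scalar curvature is the base of a hyper-K\"ahler cone $\hat{M}^{4n+4}$, its \emph{Swann bundle} \cite{Sw}. The link $S^{4n+3}$ of such a cone is called \emph{3-Sasakian}. For $n=1$, quaternionic K\"ahler means self-dual and Einstein. Compact smooth examples of $M$ are rare. In dimension four there are only $S^4$ and $\bC P^2$ \cite{Hi1}, and proofs of the LeBrun--Salamon conjecture, which predicts only symmetric spaces in higher dimensions, have recently been announced \cite{OA,HLW}. Compact orbifolds, in contrast, are abundant \cite{GL}, and $S$ is often smooth when $M$ is not \cite{BGMR}.

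The classification of these spaces, already for $\dim M=4$ and $\dim S=7$, is an old problem, see the survey \cite{BG}. It has been solved in the \emph{toric} case, in which a torus of dimension $n+1$ acts. Bielawski \cite{Bi} treated toric 3-Sasakian manifolds. Calderbank and Singer \cite{CS} proved that a compact positive self-dual Einstein orbifold with two commuting Killing fields is, up to coverings, a torus quotient of a quaternionic projective space. Outside the toric case one has examples of rather different origin: the quotients of Galicki and Nitta \cite{GN} and of Boyer, Galicki and Piccinni \cite{BGP}, and Hitchin's $\mathrm{SO}(3)$-invariant orbifolds \cite{Hi2}, which come from the sixth Painlev\'e equation. In this paper we solve the four-dimensional problem assuming only \emph{one} Killing field.

Our starting point is the conification of Alekseevsky, Cort\'es and Mohaupt \cite{ACM}, which extends a construction of Haydys \cite{Ha}. It inverts the hyper-K\"ahler reduction of a cone by a circle:
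\[
\xymatrix{
Y^{4} \ar@{|->}[r]^-{con} & \hat{M}^{8} \ar@{|->}[r]^-{red} \ar[d]^{\bH^*} & Y^{4}\\
& M^{4} &
}
\]
Away from the zeros of the moment map, the cone is rebuilt from the reduced space $Y$ with its rotating Killing field, a circle bundle whose curvature represents the K\"ahler class, and one constant. We use this as a method of classification. If $M$ is compact, then $Y$ turns out to be one of Kronheimer's possibly singular ALE spaces \cite{Kr}, so that only the K\"ahler class and the constant remain to be chosen. The difficulties lie at the zeros of the moment map and at the singular points. We deal with them by carrying out the reconstruction for the ring of holomorphic functions on the cone. The metric is then recovered from the uniqueness of K\"ahler--Einstein metrics.

In this form the argument applies to an $n$-torus acting on a cone of dimension $4n+4$, for every $n$. The result is Theorem \ref{mainThm}: after division by a finite subgroup of the torus, the cone is one of the explicit hyper-K\"ahler quotients of Definition \ref{dataDef}. For $n=1$ all these quotients occur, which gives the classification of self-dual Einstein orbifolds in Theorem \ref{sdThm}. Theorem \ref{sevenThm} lists the compact 3-Sasakian seven-manifolds with infinite automorphism group, with no ambiguity from coverings, and computes their second Betti numbers. In dimension at least $23$, smoothness forces one more Killing field, see Corollary \ref{toricCor}. Orbifolds without Killing fields are not treated here.

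Several ingredients are borrowed. We describe torus actions by divisors on the quotient as Altmann and Hausen do \cite{AH}. The algebraic counterpart of the toric case has been studied by Namikawa \cite{Na}. Our model rings are closely related to the Hamiltonian Cox spaces of Bellamy, Craw and Schedler, announced in \cite{BeG}, and our models include those of \cite{GN}. The contribution of this paper is the completeness of the list. By Odaka's theorem \cite{Od}, every isolated symplectic singularity is the vertex of a hyper-K\"ahler cone, so Theorem \ref{sevenThm} also bears on the classification of such singularities in complex dimension four. We do not use that theorem.

\section{Conification of ALE spaces}
Orbifolds are assumed connected and effective.

\begin{Def}
A {\sf hyper-K\"ahler cone} is a hyper-K\"ahler orbifold $(\hat{M},g,J_1,J_2,J_3)$ of dimension $4n+4\ge 8$ of the form $(\bR^{>0}\times S,\ dr^2+r^2g_S)$ with $S$ compact. An {\sf automorphism} of $\hat{M}$, or of the 3-Sasakian orbifold $S$, is an isometry of $\hat{M}$ which preserves $r$ and the $J_\alpha$.
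\end{Def}

We recall some standard facts, see \cite{Sw,BG}. The fields $\xi=r\partial_r$ and $J_\alpha\xi$ generate an action of $\bH^*$, and $M=\hat{M}/\bH^*$ is a compact quaternionic K\"ahler orbifold of positive scalar curvature. Every such orbifold arises in this way from its Swann bundle, to which connected groups of isometries lift as automorphisms.

With respect to $J_1$, the completion $X=\hat{M}\cup\{o\}$ is a normal affine variety. Its coordinate ring is positively graded by the action of $\bC^*\subset\bH^*$. We use the word \emph{degree} for this action and \emph{weight} for all others. The form $\sigma=\omega_2+i\omega_3$ is holomorphic symplectic of degree $2$. Since $\sigma^{n+1}$ has no zeros and is locally square integrable, $X$ has canonical, hence rational, singularities.

We have $\sigma=d\vartheta$, where $\vartheta=\frac12\iota_\xi\sigma$. For a complex group preserving $\vartheta$, with fundamental vector fields $a^\sharp$, we always use the moment map
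\begin{equation}\label{muEqu}
\langle\mu,a\rangle=\vartheta(a^\sharp).
\end{equation}
Characters are identified with their differentials. The following version of the Duistermaat--Heckman formula replaces the curvature condition of \cite{ACM}.

\begin{Lem}\label{DHLem}
Let $\lambda$ be a complex linear combination of characters. Suppose that an open subset of $\mu^{-1}(\lambda)$ is a principal bundle over a manifold $Y$, and let $L_\chi\to Y$ be the line bundle of functions of weight $\chi$. Then the reduced symplectic form satisfies $[\sigma_\lambda]=\kappa\,c_1(L_\lambda)$. Here $\chi\mapsto c_1(L_\chi)$ is extended linearly and $\kappa\neq0$ is a universal constant.
\end{Lem}
\pf For a smooth connection form $A$, the form $\vartheta-\langle\lambda,A\rangle$ is basic. Hence $\sigma_\lambda$ is cohomologous to the curvature form $d\langle\lambda,A\rangle$. \qed

Let $\Gamma\subset\mathrm{SU}(2)$ be a finite group, $\Phi$ its root system (empty if $\Gamma$ is trivial) and $\delta=(\delta_i)$ the vector of dimensions of its irreducible representations. Following \cite{Kr}, consider the action of
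\[ G=\Big(\prod \mathrm{U}(\delta_i)\Big)/\mathrm{U}(1)\quad\mbox{on}\quad V_\Gamma=(\bC^2\otimes\mathrm{End}\,\bC[\Gamma])^\Gamma\cong\bH^{|\Gamma|}.\]
The characters $\prod\det^{\zeta_i}$ of $G$, where $\zeta\cdot\delta=0$, form the weight lattice $P$ of $\Phi$. Put
\[ \fh=P\otimes\bC,\qquad N=\mu_G^{-1}(\fh),\qquad \cW=N\git G^\bC .\]
The fibres $\cW_\zeta$ of $\cW\to\fh$ are the affine surfaces underlying the ALE spaces. We need the following known properties.
\begin{enumerate}
\item[(K1)] The map $N\to\fh$ is flat and its fibres are irreducible complete intersections. The points of $N$ are representations of the McKay quiver with dimension vector $\delta$, and the closed orbits consist of the semisimple ones. The simple representations form a principal $G^\bC$-bundle over an open set $\cW^\circ\subset\cW$, which is smooth over $\fh$ and omits finitely many points of each fibre \cite{CB,Kr}. This defines line bundles $L_\zeta$, $\zeta\in P$, on $\cW^\circ$.
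\item[(K2)] The graded family $\cW\to\fh$ is the pull-back of the semi-universal deformation of $\bC^2/\Gamma$ under the quotient map $\varpi$ of $\fh$ by the Weyl group \cite{CaS}. Every graded flat deformation of $\bC^2/\Gamma$ over a positively graded affine space is a graded pull-back of the semi-universal one \cite{Sl}.
\item[(K3)] There is a projective simultaneous minimal resolution $\tilde{\cW}\to\cW$, differentiably trivial over $\fh$. The $L_\zeta$ extend to $\tilde{\cW}$, and $c_1$ identifies $P$ with the second integral cohomology of each fibre. The classes of the exceptional curves over $\zeta\in\fh$ form a basis of the system of roots orthogonal to $\zeta$ \cite{Kr,KN,CaS}.
\end{enumerate}

Let $\Lambda$ be a lattice of rank $n$ and $\theta:\Lambda_\bQ\to P_\bQ$ a linear map. We denote by $W_\theta\supset W_\theta^\circ$ the pull-backs of $\cW\supset\cW^\circ$ to $\Lambda_\bC$, and by $\Phi_\theta$ the set of roots orthogonal to the image of $\theta$. As a flat family of surfaces with Kleinian singularities over a smooth base, $W_\theta$ is normal and has rational singularities.

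\begin{Lem}\label{ClLem}
The map $\zeta\mapsto L_\zeta$ induces an isomorphism of $P/\bZ\Phi_\theta$ onto the divisor class group $\Cl(W_\theta)$.
\end{Lem}
\pf Let $\tilde{W}\to W_\theta$ be the resolution obtained from (K3). Then $c_1:\mathrm{Pic}(\tilde{W})\to H^2(\tilde{W},\bZ)=P$ is onto. A line bundle in its kernel is analytically trivial, since $H^1(\tilde{W},\cO)=0$. It therefore descends to $W_\theta$, and a normal positively graded ring has trivial Picard group. Thus $\mathrm{Pic}(\tilde{W})=P$.

The group $\Cl(W_\theta)$ is the quotient of $\mathrm{Pic}(\tilde W)$ by the exceptional divisors. For dimensional reasons each of these dominates $\Lambda_\bC$. It meets a general fibre in exactly one exceptional curve, because these curves have distinct cohomology classes and there is no monodromy. By (K3) their classes generate $\bZ\Phi_\theta$. \qed

\begin{Def}\label{dataDef}
{\sf Conification data} $(\Gamma,\theta,u)$ of rank $n$ consist of a finite group $\Gamma\subset\mathrm{SU}(2)$ and an injective homomorphism
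\[ \iota=(\theta,u_1,\ldots,u_k):\Lambda\to P\oplus\bZ^k,\qquad \Lambda\cong\bZ^n,\quad k\ge0,\]
where the $u_i$ are nonzero and pairwise non-proportional. Let $K\subset G\times\mathrm{U}(1)^k$ be the common kernel of the characters in $\iota(\Lambda)$. We denote by $\hat{M}(\Gamma,\theta,u)$ the hyper-K\"ahler quotient of $(V_\Gamma\oplus\bH^k)\setminus\{0\}$ by $K$ at level zero, and by
\[ M(\Gamma,\theta,u)=\hat{M}(\Gamma,\theta,u)/\bH^*\]
the corresponding quaternionic K\"ahler quotient of $\bH P^{|\Gamma|+k-1}$.
\end{Def}

These spaces have dimensions $4n+4$ and $4n$ and may be singular. The torus with character lattice $\Lambda$ acts on them. By the Kempf--Ness theorem, $\hat{M}(\Gamma,\theta,u)$ with its vertex added is the affine quotient $\tilde{N}\git K^\bC$, where
\[ \tilde{N}=\{(v,x,y,\lambda)\in V_\Gamma\times\bC^k\times\bC^k\times\Lambda_\bC\ |\ \mu_G(v)=\theta(\lambda),\ x_iy_i=u_i(\lambda)\}.\]

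\begin{Prop}\label{ringProp}
The coordinate ring of $\tilde{N}\git K^\bC$ is
\begin{equation}\label{ringEqu}
\bigoplus_{\chi\in\Lambda}\ \prod_{i=1}^k u_i(\lambda)^{\max(0,-u_i(\chi))}\cdot H^0(W_\theta^\circ,L_{\theta(\chi)}).
\end{equation}
\end{Prop}
\pf The quotient of $\tilde{N}$ by $G^\bC\times(\bC^*)^k$ is $W_\theta$. We have to compute the global sections of the sheaf $\mathcal{F}_\chi$ on $W_\theta$ of functions of weight $\iota(\chi)$. Over $W_\theta^\circ$ it is the invertible sheaf
\[ L_{\theta(\chi)}\cdot\prod x_i^{\max(0,u_i(\chi))}y_i^{\max(0,-u_i(\chi))}.\]
The substitution $x_i=1$, $y_i=u_i(\lambda)$ gives (\ref{ringEqu}), provided that sections over $W_\theta^\circ$ extend uniquely to $W_\theta$.

Consider the linear functions $u_i$ and $\theta(\cdot)\cdot\beta$, for integer vectors $0\le\beta\le\delta$. Call $\lambda$ \emph{generic} if only those vanish at $\lambda$ which vanish identically. Let $(v,x,y,\lambda)$ have a closed orbit, with $\lambda$ generic. Then $v$ is a sum of simple representations with dimension vectors $\beta_j$ and multiplicities $e_j$. The trace of the moment map equation gives $\theta(\lambda)\cdot\beta_j=0$, so $\theta(\chi)\cdot\beta_j=0$ for all $\chi$. Hence $\iota(\chi)$ is trivial on the stabiliser $\prod\mathrm{GL}(e_j)/\bC^*$, and there are functions of weights $\pm\iota(\chi)$ which do not vanish on the orbit. Thus $\mathcal{F}_\chi$ is invertible over the generic $\lambda$. By normality of $W_\theta$, sections extend over this set.

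By (K1), the points of $\tilde{N}$ at which $v$ is not simple and $\lambda$ is not generic have codimension at least two. Functions extend uniquely across them, because $\tilde{N}$ is a complete intersection. \qed

\noindent
{\bf Remark:} Let $n=1$, so that $k\le 1$. The reduction of $\hat{M}(\Gamma,\theta,u)$ at a nonzero level is the ALE space with K\"ahler class proportional to $\theta$. The Hamiltonian used in \cite{ACM} to invert this reduction is the restriction of $r^2/2$ to the level set, see \cite{ACDM}. There the summand $\bH^k$ contributes to $r^2$ a constant proportional to $|u_1|$. So $u$ encodes the free constant of the conification.

\section{Hyper-K\"ahler cones with a torus action}

\begin{Th}\label{mainThm}
Let $\hat{M}$ be a hyper-K\"ahler cone of dimension $4n+4$ on which an $n$-dimensional torus $T$ acts effectively by automorphisms. Then there exist a finite subgroup $F\subset T$ and conification data $(\Gamma,\theta,u)$ of rank $n$ such that $\hat{M}/F$ is isomorphic to $\hat{M}(\Gamma,\theta,u)$.
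\end{Th}
By an isomorphism we mean a homeomorphism which preserves $r$ and identifies the hyper-K\"ahler structures on the dense open set where $K$ acts freely.

\medskip
\pf Let $X=\Spec R$ be the completion of $\hat{M}$ and $\Lambda$ the character lattice of $T$. The group $T^\bC$ acts on $X$, and $R=\bigoplus_{\chi\in\Lambda}R_\chi$. We denote by $\pi:X\to W=\Spec R_0$ the quotient map and write $o$ also for the vertex of $W$. The moment map descends to $\mu:W\to\Lambda_\bC$, with fibres $W_\lambda$.

We begin with two observations. The element $j\in\bH^*$ acts antiholomorphically and commutes with $T$. Therefore
\begin{equation}\label{jEqu}
f\mapsto\overline{f\circ j}\quad\mbox{maps $R_\chi$ onto $R_{-\chi}$ and preserves degrees.}
\end{equation}
The weights which occur in $R$ thus form a group, which is $\Lambda$ by effectiveness. If $f_\pm\in R_{\pm\chi}$, then $f_+f_-$ is a function on $W$. Applying this to a basis of $\Lambda$, we see that $\pi$ is a principal bundle over a dense open set, and also near every closed free orbit. In particular, $\dim W=n+2$. The second observation is:
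\begin{equation}\label{reflEqu}
\mbox{an element of $\bC^*\times T^\bC$ fixing a divisor pointwise acts trivially.}
\end{equation}
Indeed, it multiplies $\sigma$ by a constant, which is $1$ because $\sigma$ does not restrict to zero on a divisor. Its differential at a general point of the divisor is then semisimple, has determinant $1$ and fixes a hyperplane. So it is the identity.

Next we describe $\pi$ away from the vertex.

\begin{Lem}\label{sliceLem}
Let $x\neq o$ have a closed $T^\bC$-orbit, with stabiliser of dimension $h$. There are an extension $H$ of the stabiliser by the local orbifold group and a faithful symplectic representation $V$ of $H$, $\dim V=2h+2$, with the following property. A $\pi$-saturated neighbourhood of the orbit is equivariantly biholomorphic to a saturated neighbourhood of the zero section in
\[ T^\bC\times_H(\bC^{n-h}\times V).\]
Here $H$ acts trivially on $\bC^{n-h}$. In suitable affine coordinates $\mu$ is the map $(\nu,v)\mapsto(\nu,\mu_V(v))$, and the Poisson bracket of invariant functions is that of $V$.
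\end{Lem}
\pf The stabiliser is the complexification of $T_x\subset T$. The lifts of $T_x$ to an orbifold chart centred at $x$ form a compact group preserving $\sigma$ and $\mu$. Let $H$ be its complexification and $\mathfrak{a}$ a complement of $\Lie H$ in $\Lie T^\bC$. The components of $\nu=(\mu-\mu(x))|_{\mathfrak{a}}$ are invariant, Poisson commute and have independent differentials. By the equivariant Darboux--Carath\'eodory theorem, the chart is a neighbourhood of $0$ in a symplectic product $T^*\mathfrak{a}\times V$. The $\nu$ are the momenta of the first factor, and the compact group acts only on $V$, linearly and faithfully. Setting the positions in $T^*\mathfrak{a}$ equal to zero gives a slice. The holomorphic slice theorem \cite{Sn} extends this description to a saturated neighbourhood. \qed

The identity component $H^0$ is a torus. In suitable symplectic coordinates $x_0,y_0,\ldots,x_h,y_h$ on $V$ it is the subgroup $\prod t_i^{b_i}=1$ of the diagonal torus, where $b\neq0$ and all $b_i\ge0$. Its invariants are generated by
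\[ z_i=x_iy_i,\qquad p_+=\prod x_i^{b_i},\qquad p_-=\prod y_i^{b_i},\]
and $\mu_V=z$ modulo $\bC b$. The scheme-theoretic fibres of $\mu_V$ on $V\git H^0$ are therefore the surfaces
\begin{equation}\label{AEqu}
p_+p_-=\prod_i(c_i+b_it)^{b_i},\qquad c_i\in\bC .
\end{equation}
They have singularities of type A, and the Poisson structure is nondegenerate at their smooth points.

\begin{Lem}\label{flatLem}
The map $\mu:W\to\Lambda_\bC$ is flat. Its fibres are normal surfaces, symplectic outside finite sets. The central fibre $W_0$ is isomorphic to $\bC^2/\Gamma$ with its standard grading, for a finite group $\Gamma\subset\mathrm{SU}(2)$. If $\hat{M}$ is a manifold, then the fibres $W_\lambda$, $\lambda\neq0$, have only singularities of type A.
\end{Lem}
\pf Away from $o$, the fibres are locally quotients of the surfaces (\ref{AEqu}) by finite groups of Poisson automorphisms. So they are normal surfaces, symplectic outside isolated points. If $\hat{M}$ is a manifold, then $H\subset T^\bC$ lies in a maximal torus of $\mathrm{Sp}(V)$, and (\ref{AEqu}) applies to $H$ itself.

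By Boutot's theorem \cite{Bo}, $W$ has rational singularities and is thus Cohen--Macaulay. Hence $\mu$ is flat, and $W_0$ is normal also at $o$ by Serre's criterion. By homogeneity, $W_0$ is irreducible and $W_0\setminus\{o\}$ is smooth, with a symplectic form $\sigma_0$ of degree $2$.

Choose a closed orbit over a point of $W_0\setminus\{o\}$, and on it a point $x$ at which $r$ is minimal. At $x$ the Killing fields of $T$ are orthogonal to $J_1\xi$, by minimality, and to $J_2\xi$ and $J_3\xi$, since $\mu(x)=0$. This condition is $\bH^*$-invariant. As $r^2$ is convex along the orbits of $\exp(i\,\Lie T)$, every point of $\bH^*x$ lies in $\mu^{-1}(0)$ and minimises $r$ on its $T^\bC$-orbit. In particular, it is not mapped to $o$ by $\pi$.

The orbit map of $\bH^*=\bC^2\setminus\{0\}$ is holomorphic. So it induces a graded morphism $\bC^2\to W_0$ under which only $0$ is mapped to $o$. This morphism is finite and surjective. The pull-back of $\sigma_0$ is a nonzero two-form of degree $2$, hence constant. Therefore $\bC^2\setminus\{0\}\to W_0\setminus\{o\}$ is the universal covering. Its deck transformations commute with dilations and preserve the two-form, so they form a finite subgroup of $\mathrm{SL}(2,\bC)$. \qed

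For $0\neq u\in\Lambda_\bQ^*$, the principal divisor $B_u=\{u\circ\mu=0\}\subset W$ is normal by Lemma \ref{flatLem} and connected by homogeneity. Hence it is a prime divisor. Choose nonzero homogeneous rational functions $f^\chi$ on $X$ of weight $\chi$, such that $f^{\chi+\chi'}=f^\chi f^{\chi'}$.

\begin{Lem}\label{divLem}
There are a linear map $\Delta$ from $\Lambda$ to the $\bQ$-divisors on $W$ and pairwise non-proportional nonzero elements $u_1,\ldots,u_k\in\Lambda_\bQ^*$ such that
\begin{equation}\label{REqu}
R_\chi=f^\chi\cdot H^0\Big(W,\cO\big(\big\lfloor\Delta(\chi)+\sum_i\min(0,u_i(\chi))B_{u_i}\big\rfloor\big)\Big).
\end{equation}
For general $\lambda$, the map $\pi$ is a principal bundle near all but finitely many points of $W_\lambda$.
\end{Lem}
\pf We first show that every $T^\bC$-invariant prime divisor $D\subset X$ is of one of two types.
\begin{enumerate}
\item[(i)] The general orbit in $D$ is closed and free. Then $\pi(D)$ is a divisor, near the general point of which $\pi$ is a principal bundle.
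\item[(ii)] $\pi(D)=B_u$ for some $u$, and the closed orbit over the general point of $B_u$ has isotropy algebra $\bC u$.
\end{enumerate}

Suppose that $\pi(D)=\{o\}$. By the Hilbert--Mumford criterion, some one-parameter subgroup $\gamma_t$ of $T^\bC$ contracts $D$ to $o$ as $t\to0$. Choose a small complex two-dimensional ball in $D$, consisting of smooth points of $X$, on which $\sigma\neq0$. Since $\sigma$ is invariant and has constant norm, we have on this ball
\[ \sigma\wedge\bar{\sigma}\le\mathrm{const}\cdot\big(dd^c(r^2\circ\gamma_t)\big)^2 .\]
The functions $r^2\circ\gamma_t$ tend uniformly to zero. By the Chern--Levine--Nirenberg inequality, so does the integral of the right-hand side over a smaller ball. This is a contradiction.

Hence $D$ contains a closed orbit different from $o$, and we can lift $D$ to $\bC^{n-h}\times V$ by Lemma \ref{sliceLem}. A point of this space has a closed $H^0$-orbit with finite stabiliser if all $z_i$ are nonzero. The same holds if exactly one $z_i$ vanishes and $b_i\neq0$. If the lift contains such a point, then the general orbit in $D$ is closed with finite stabiliser. That stabiliser fixes $D$ pointwise, so (\ref{reflEqu}) gives (i).

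Otherwise the lift has a component $x_i=0$ or $y_i=0$ with $b_i=0$. Then the $i$-th factor of the diagonal torus lies in $H^0$. Its Lie algebra is spanned by some $u\in\Lambda_\bQ^*$, and $u\circ\mu$ is a nonzero multiple of $z_i$ by (\ref{muEqu}). So $\pi(D)=B_u$. On the general closed orbit over $B_u$ only the coordinates $x_i$ and $y_i$ vanish, which gives (ii).

Every prime divisor of $W$ is the image of some $D$, and only finitely many isotropy algebras occur. Thus $\pi$ is a principal bundle outside finitely many $B_u$ and a set of codimension two. This proves the last assertion.

A rational function of weight $\chi$ has the form $\psi f^\chi$ with $\psi\in\bC(W)$. It is regular if and only if
\[ e_D\,\mathrm{ord}_{\pi(D)}\psi+\mathrm{ord}_Df^\chi\ge0\]
for all invariant prime divisors $D$, where $e_D$ is the multiplicity of $D$ in the pull-back of $\pi(D)$. So the coefficient of a prime divisor $E\subset W$ in the description of $R_\chi$ is
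\begin{equation}\label{minEqu}
\min_{\pi(D)=E}\ e_D^{-1}\,\mathrm{ord}_Df^\chi .
\end{equation}
In case (i) this is an integral linear function of $\chi$. In case (ii), let $\chi$ be trivial on the stabiliser of the general closed orbit over $B_u$. Then some $\psi f^\chi\in R_\chi$ does not vanish on that orbit, and hence not on any $D$ over $B_u$. So all terms in (\ref{minEqu}) are equal to $-\mathrm{ord}_{B_u}\psi$. The linear functions in (\ref{minEqu}) thus differ by rational multiples of $u$. Their minimum is a linear function plus $\min(0,a\,u(\chi))$, with $a\in\bQ_{\ge0}$. We obtain (\ref{REqu}) by taking for the $u_i$ the nonzero elements $a\,u$. \qed

The next lemma shows that a single linear map determines both the family $W$ and the divisor classes of $\Delta$.

\begin{Lem}\label{periodLem}
There are a linear map $\theta:\Lambda_\bQ\to P_\bQ$ and a graded isomorphism $W\cong W_\theta$ over $\Lambda_\bC$, preserving the symplectic forms of the fibres, such that $\Delta(\chi)$ has the class $\theta(\chi)$ in $\Cl(W_\theta)_\bQ=P_\bQ/\bQ\Phi_\theta$. The map $\theta$ may be replaced by any translate under the Weyl group.
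\end{Lem}
\pf By Lemma \ref{flatLem} and (K2), $W$ is the pull-back of the semi-universal family under a homogeneous polynomial map $c$. On both $W$ and $\cW$, the symplectic forms of the fibres generate the relative canonical sheaf outside codimension two. All units being constant, they are constant multiples of the pull-back of the residue form of the semi-universal family. After a dilation of that family the two constants are equal.

Since $\varpi$ is finite and surjective, there is a small general ball $U\subset\Lambda_\bC$ on which $c=\varpi\circ p$ with $p:U\to\fh$ holomorphic. Any Weyl translate of $p$ has the same property. We may assume that the set $\Phi'$ of roots orthogonal to $p(\lambda)$ does not depend on $\lambda\in U$. Let $W_\lambda^*\subset W_\lambda\cong\cW_{p(\lambda)}$ be the complement of a finite set, contained in $\cW^\circ$, over which $\pi$ is a principal bundle. By (K3),
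\begin{equation}\label{HEqu}
H^2(W_\lambda^*,\bQ)=P_\bQ/\bQ\Phi'\cong(\Phi')^\perp\subset P_\bQ .
\end{equation}
The Chern classes of the principal bundle define a linear map $\theta:\Lambda_\bQ\to(\Phi')^\perp$. It does not depend on $\lambda\in U$, since compact cycles in $W_\lambda^*$ persist in nearby fibres.

Now apply Lemma \ref{DHLem} to $X$ and to $V_\Gamma$. This gives
\[ \kappa\,\theta(\lambda)=[\sigma_\lambda]=\kappa\,p(\lambda),\qquad\lambda\in U .\]
Hence $c=\varpi\circ\theta$ on $U$, and therefore everywhere. It follows that $W\cong W_\theta$ and $\Phi'=\Phi_\theta$. On $W_\lambda^*$, the line bundle of functions of weight $\chi$ is $\cO(\Delta(\chi))$. So the class of $\Delta(\chi)$ is $\theta(\chi)$, by (\ref{HEqu}) and Lemma \ref{ClLem}. \qed

Choose $m>0$ such that $\theta$, $\Delta$ and the $u_i$ are integral on $m\Lambda$ and $\cO(\Delta(\chi))\cong L_{\theta(\chi)}$ on $W_\theta^\circ$ for all $\chi\in m\Lambda$. Let $F\subset T$ be the $m$-torsion subgroup. The coordinate ring of $X/F$ is $\bigoplus_{\chi\in m\Lambda}R_\chi$. From now on we replace $\hat{M}$, $T$ and $\Lambda$ by $\hat{M}/F$, $T/F$ and $m\Lambda$.

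\medskip\noindent
{\bf Claim 1:} $(\Gamma,\theta,u)$ are conification data, and there is a graded $T^\bC$-equivariant isomorphism $X\cong\tilde{N}\git K^\bC$ over $W$.

If $\iota(\chi)=0$, then (\ref{REqu}) shows that $R_\chi$ contains a unit, so $\chi=0$. Thus $\iota$ is injective. Fix isomorphisms $\cO(\Delta(\chi))\cong L_{\theta(\chi)}$ for a basis of $\Lambda$ and extend them multiplicatively. By (\ref{ringEqu}) and (\ref{REqu}), they define an isomorphism of rings.

Each of the chosen isomorphisms is unique up to a constant factor, and hence homogeneous. So the ring isomorphism shifts the degrees in $R_\chi$ by a linear function of $\chi$. By (\ref{jEqu}), the lowest degrees in the weights $\chi$ and $-\chi$ agree. The same holds for the model, since $j$ preserves $\tilde{N}\subset V_\Gamma\oplus\bH^k$. Therefore the shift is zero. This proves Claim 1.

We denote by $r'$, $\sigma'$ and $J_\alpha'$ the structures of the model, transported to $X$.

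\medskip\noindent
{\bf Claim 2:} $r'=r\circ\varphi$ for some $\varphi$ in the identity component of the group of graded automorphisms of $X$.

The function $r'$ is continuous, positive on $\hat{M}$, and satisfies $r'(tx)=|t|r'(x)$ for $t\in\bC^*$. On the Zariski open set where $v$ is simple and all $u_i(\lambda)\neq0$, its square is a smooth potential of the quotient metric, with volume form proportional to $(\sigma'\wedge\bar{\sigma}')^{n+1}$. In particular, $\log r'$ is plurisubharmonic there, and by continuity on all of $\hat{M}$.

The forms $\sigma$ and $\sigma'$ have the same moment map and the same reductions $\sigma_\lambda$. Hence the contractions of $\sigma^{n+1}$ and $(\sigma')^{n+1}$ with the $n$ generators of $T^\bC$ agree, and so $\sigma^{n+1}=(\sigma')^{n+1}$.

Consider the twistor space $Z=\hat{M}/\bC^*$. It is a Fano variety with quotient singularities, and by (\ref{reflEqu}) it has no orbifold divisor. The equation for the volume form says that $dd^c\log r$ and $dd^c\log r'$ descend to solutions of the K\"ahler--Einstein equation on a Zariski open subset of $Z$. They have continuous local potentials, whose Monge--Amp\`ere measures do not charge analytic sets. So they are weak K\"ahler--Einstein metrics on $Z$.

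On a log terminal Fano variety, any two such metrics differ by the flow of a holomorphic vector field \cite[Theorem 5.1]{BBEGZ}. This flow lifts to $X$, because $R$ is the section ring of a divisor class on $Z$ which it preserves. For the lift $\varphi$, the function $\log r'-\log (r\circ\varphi)$ is pluriharmonic on $Z$, hence constant. A dilation removes the constant. This proves Claim 2.

We may now assume that $r'=r$, so that the two structures have the same metric and the same $J_1$.

\medskip\noindent
{\bf Claim 3:} The flow of a Killing field preserving $r$ and $J_1$ carries $\sigma$ to $\sigma'$.

The holomorphic form $\sigma'$ is bounded, so it extends to a parallel form on the orbifold $\hat{M}$. The endomorphism $A=J_2^{-1}J_2'$ is parallel and unitary with respect to $J_1$, and $\sigma'=\sigma(A\,\cdot,\cdot)$. In particular, $A$ is symmetric with respect to $\sigma$. Write $A=e^{2C}$, where $C$ is a complex polynomial in $A$. Then $C$ is parallel, skew-Hermitian and symmetric with respect to $\sigma$.

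The vector field $C\xi$ has covariant derivative $C$. It is therefore a Killing field preserving $r$, $J_1$ and $C$, and it is complete. Since $\mathcal{L}_{C\xi}\sigma=2\sigma(C\,\cdot,\cdot)$, its flow at time one pulls $\sigma$ back to $\sigma'$. This proves Claim 3 and the theorem. \qed

Applying Theorem \ref{mainThm} to the Swann bundle and dividing by $\bH^*$, we obtain:

\begin{Cor}\label{qkCor}
Let $M$ be a compact quaternionic K\"ahler orbifold of dimension $4n$ and positive scalar curvature, with an effective isometric action of an $n$-torus $T$. Then $M/F$ is homothetic to one of the spaces $M(\Gamma,\theta,u)$, for some finite subgroup $F\subset T$.
\end{Cor}

\section{Application to self-dual Einstein orbifolds and 3-Sasakian manifolds}
For $n=1$, conification data consist of $\Gamma$, a weight $\theta\in P$ and an integer $u\ge0$ with $(\theta,u)\neq0$, where $u=0$ stands for $k=0$. Explicitly, $M(\Gamma,\theta,u)$ is the quaternionic K\"ahler quotient
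\[
\begin{array}{lll}
\mbox{of }\ \bH P^{|\Gamma|-1} & \mbox{by }\ \{g\in G\ |\ \theta(g)=1\} & \mbox{if } u=0,\\[2pt]
\mbox{of }\ \bH P^{|\Gamma|} & \mbox{by }\ \{(g,t)\in G\times\mathrm{U}(1)\ |\ \theta(g)t^u=1\} & \mbox{if } u>0 .
\end{array}
\]

\begin{Th}\label{sdThm}
For $n=1$, every $M(\Gamma,\theta,u)$ is a compact self-dual Einstein orbifold of positive scalar curvature with a nonzero Killing field. Conversely, every such orbifold is homothetic to a finite cyclic orbifold cover of some $M(\Gamma,\theta,u)$.
\end{Th}
\pf The isometry group of a compact orbifold with a nonzero Killing field contains a circle. So the second statement follows from Corollary \ref{qkCor}.

For the first, we have to show that $\hat{M}(\Gamma,\theta,u)$ is an orbifold on which the metric is smooth. At a point of the zero level of $K$, the hyper-K\"ahler moment map of $G\times\mathrm{U}(1)^k$ takes a value $(\theta,u)\otimes\eta$ with $\eta\in\bR^3$.

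If $\eta=0$, then the component in $\bH^k$ vanishes, and $v\neq0$ has a closed orbit over a point of $\cW_0\setminus\{o\}\subset\cW^\circ$. Thus $v$ is simple and the stabiliser in $K$ is finite. If $\eta\neq0$, an element of $\bH^*$ moves the point into the set $\lambda\neq0$. By the proof of Proposition \ref{ringProp}, the quotient is there a $\bC^*$-bundle over $W_\theta$. By homogeneity it is locally the product of $\bC^2$ with a surface with Kleinian singularities.

A hyper-K\"ahler quotient is locally biholomorphic to the linear quotient of its quaternionic slice representation, and its orbit type strata have even complex dimension \cite{Ma}. Hence the analytic type is constant along $\bH^*$-orbits. We conclude that $\hat{M}(\Gamma,\theta,u)$ has only quotient singularities, and that $\sigma$ is nondegenerate outside codimension two.

As $\sigma^2$ has positive degree and (\ref{reflEqu}) applies, the quotient $Z$ by $\bC^*$ is a Fano variety with quotient singularities. As in Claim 2, $dd^c\log r$ is a weak K\"ahler--Einstein metric on $Z$. Such a metric is a smooth orbifold metric at quotient singularities \cite{LT}. So the cone metric is smooth, and $\sigma$ is parallel by continuity. The residual circle provides the Killing field. \qed

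In particular, Hitchin's orbifolds \cite{Hi2} are cyclic covers of quotients of quaternionic projective spaces.

To list the smooth 3-Sasakian seven-manifolds we must keep track of the covering. Let $\Pi$ be the set of simple roots of $\Phi$.

\begin{Def}
Let $I\subset\Pi$, $d\in P$ and $\epsilon\in\{0,1\}$, and let $\theta\in P_\bQ$ be the orthogonal projection of $d$ to $I^\perp$. We call $(\Gamma,I,d,\epsilon)$ {\sf admissible} if
\begin{enumerate}
\item[(a)] $\langle\theta,\alpha\rangle>0$ for all $\alpha\in\Pi\setminus I$, and $(\theta,\epsilon)\neq0$;
\item[(b)] every connected component of $I$ in the Dynkin diagram is a chain $\alpha_1,\ldots,\alpha_{\ell-1}$ for which $\sum_s s\langle d,\alpha_s\rangle$ is prime to $\ell$.
\end{enumerate}
To such data we associate the ring
\begin{equation}\label{sevenEqu}
R(\Gamma,I,d,\epsilon)=\bigoplus_{\chi\in\bZ}\lambda^{\epsilon\max(0,-\chi)}H^0(W_\theta^\circ,L_{\chi d}).
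\end{equation}
\end{Def}

\begin{Th}\label{sevenThm}
For admissible data, $\Spec R(\Gamma,I,d,\epsilon)$ is the completed cone over a compact 3-Sasakian seven-manifold $S$ with a circle of automorphisms, and
\[ b_2(S)=|\Pi|-|I|+\epsilon-1 .\]
Its hyper-K\"ahler structure is lifted from its cyclic quotient $\hat{M}(\Gamma,m\theta,m\epsilon)$, for sufficiently divisible $m$. Every compact 3-Sasakian seven-manifold with infinite automorphism group is of this form.
\end{Th}
\pf We first explain condition (b). Assume (a), and let $X$ be the spectrum of (\ref{sevenEqu}). Over $W_\theta^\circ$ it is locally $W_\theta^\circ\times\bC^*$ if $\epsilon=0$, and the hypersurface $xy=\lambda$ in $W_\theta^\circ\times\bC^2$ if $\epsilon=1$. Both are smooth.

For $\lambda\neq0$, the singular points of the fibre $W_\lambda$ correspond to the components of $I$. Near such a point $W_\theta$ is $(\bC^2/\Gamma')\times\bC$, and $L_d$ is given by a character of $\Gamma'$. So $X$ is locally $(\bC^*\times\bC^2)/\Gamma'\times\bC$, which is smooth if and only if that character is injective. The character group of $\Gamma'$ is the quotient of the weight lattice of the component by its root lattice. For a chain this is $\bZ/\ell$, and the class of $d$ is $\sum_s s\langle d,\alpha_s\rangle$. Hence (b) holds if and only if $X$ is smooth over $\lambda\neq0$.

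Now let $S$ be a compact 3-Sasakian seven-manifold and $T$ a circle of automorphisms. We use the lemmas in the proof of Theorem \ref{mainThm}, without dividing by $F$. Choose $\theta$ dominant, and let $I$ be the set of simple roots orthogonal to it.

If all invariant divisors are of type (i), then $\Delta$ is integral and we put $\epsilon=0$. Otherwise $T$ fixes a surface, and by effectiveness it acts on the normal plane with weights $\pm1$. In the local model we then have $\mu=xy$. So there are exactly two divisors over $W_0$, both with $e_D=1$, and the orders of $f^\chi$ along them differ by $\chi$. By (\ref{minEqu}), $\Delta$ is again integral and $u_1=1$, and we put $\epsilon=1$.

By Lemmas \ref{ClLem} and \ref{periodLem}, $\cO(\Delta(1))\cong L_d$ for some $d\in P$ with projection $\theta$. Thus (\ref{REqu}) becomes (\ref{sevenEqu}). Condition (a) holds by Claim 1, and (b) by smoothness. The automorphisms in Claims 2 and 3 are generated by vector fields, so they lift from $X/F$ to $X$. Hence the hyper-K\"ahler structure is isomorphic to the lifted one.

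Conversely, let the data be admissible, and choose $m$ with $m(d-\theta)\in\bZ I$. The ring (\ref{sevenEqu}) is a normal domain. By Lemma \ref{ClLem} and Proposition \ref{ringProp}, the quotient of its spectrum $X$ by the $m$-th roots of unity is the completion of $\hat{M}(\Gamma,m\theta,m\epsilon)$.

This quotient has no divisor over $W_\theta\setminus W_\theta^\circ$. Indeed, over $\lambda\neq0$ it is a $\bC^*$-bundle over $W_\theta$, and over $\lambda=0$ the non-simple points have codimension at least two in $\tilde{N}$. Over $W_\theta^\circ$ the roots of unity act freely outside codimension two. By Theorem \ref{sdThm} and purity of the branch locus, $X\setminus\{o\}$ is therefore an orbifold cover of a hyper-K\"ahler cone. It inherits the hyper-K\"ahler structure and a circle action.

The singular set of this cone is $\bH^*$-invariant. An $\bH^*$-orbit either meets the set $\lambda\neq0$, or it has $\eta=0$ and lies over $W_\theta^\circ$, as in the proof of Theorem \ref{sdThm}. In both cases it consists of smooth points. So $S$ is a manifold.

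Finally, $Z$ is a Fano orbifold, so the Gysin sequence gives $b_2(S)=b_2(Z)-1=\mathrm{rank}\,\Cl(X)$. The group $\Cl(X)$ is the group of invariant divisors modulo the divisors of the functions $\psi f^\chi$. The invariant prime divisors correspond to the prime divisors of $W_\theta$, except that $1+\epsilon$ of them lie over $W_0$. Hence $\Cl(X)$ is the quotient of $\Cl(W_\theta)\oplus\bZ^\epsilon$ by the class of $\mathrm{div}f^1$. That class has infinite order, because all units are constant. Lemma \ref{ClLem} now gives the formula for $b_2(S)$. \qed

\begin{Ex}
For $I=\emptyset$ condition (b) is void. So every regular dominant weight of a nonempty $\Phi$ gives two 3-Sasakian seven-manifolds, with $b_2=|\Pi|-1$ and $b_2=|\Pi|$. In types D and E they are not toric. Indeed, a second circle commuting with $T$ would act nontrivially on $W$ and fix $\mu$. It would thus act nontrivially on $W_0=\bC^2/\Gamma$, preserving $\sigma_0$ and the grading, which forces $\Gamma$ to be cyclic.
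\end{Ex}

In high dimensions, types D and E do not give manifolds.

\begin{Cor}\label{toricCor}
Let $S$ be a compact 3-Sasakian manifold of dimension $4n+3$, $n\ge5$, whose automorphism group has rank at least $n$. Then $S$ is toric.
\end{Cor}
\pf Suppose that $\Gamma$ is not cyclic. Then $\Phi$ contains a subsystem of type $D_4$. Since $n\ge5$, there is some $\lambda\neq0$ such that $\theta(\lambda)$ is orthogonal to it. By Lemma \ref{periodLem} and (K3), $W_\lambda$ has a singularity of type D or E, which contradicts Lemma \ref{flatLem}.

Hence $\Gamma$ is cyclic, and $K$ has codimension $n+1$ in a maximal torus of $\mathrm{Sp}(|\Gamma|+k)$. The quotient torus gives $n+1$ independent commuting infinitesimal automorphisms of $\hat{M}/F$, and these lift to $\hat{M}$. \qed

\noindent
{\bf Remark:} The bound $n\ge5$ is sharp. The homogeneous 3-Sasakian manifold of the group $\mathrm{SO}(8)$ has dimension $19$, and its automorphism group has rank $4$.

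\begin{thebibliography}{BBEGZ}
\bibitem[ACDM]{ACDM} D.V.\ Alekseevsky, V.\ Cort\'es, M.\ Dyckmanns and T.\ Mohaupt, {\it Quaternionic K\"ahler metrics associated with special K\"ahler manifolds}, J.\ Geom.\ Phys.\ {\bf 92} (2015).
\bibitem[ACM]{ACM} D.V.\ Alekseevsky, V.\ Cort\'es and T.\ Mohaupt, {\it Conification of K\"ahler and hyper-K\"ahler manifolds}, Comm.\ Math.\ Phys.\ {\bf 324} (2013).
\bibitem[AH]{AH} K.\ Altmann and J.\ Hausen, {\it Polyhedral divisors and algebraic torus actions}, Math.\ Ann.\ {\bf 334} (2006).
\bibitem[BeG]{BeG} G.\ Bellamy and T.\ Gannon, {\it Crepant partial resolutions of the nilpotent cone via Hamiltonian reduction}, arXiv:2608.25994.
\bibitem[BBEGZ]{BBEGZ} R.\ Berman, S.\ Boucksom, P.\ Eyssidieux, V.\ Guedj and A.\ Zeriahi, {\it K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J.\ reine angew.\ Math.\ {\bf 751} (2019).
\bibitem[Bi]{Bi} R.\ Bielawski, {\it Complete hyperk\"ahler $4n$-manifolds with a local tri-Hamiltonian $\bR^n$-action}, Math.\ Ann.\ {\bf 314} (1999).
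\bibitem[Bo]{Bo} J.-F.\ Boutot, {\it Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent.\ Math.\ {\bf 88} (1987).
\bibitem[BG]{BG} C.P.\ Boyer and K.\ Galicki, {\it 3-Sasakian manifolds}, Surveys in Differential Geometry VI, International Press, 1999.
\bibitem[BGMR]{BGMR} C.P.\ Boyer, K.\ Galicki, B.M.\ Mann and E.G.\ Rees, {\it Compact 3-Sasakian 7-manifolds with arbitrary second Betti number}, Invent.\ Math.\ {\bf 131} (1998).
\bibitem[BGP]{BGP} C.P.\ Boyer, K.\ Galicki and P.\ Piccinni, {\it 3-Sasakian geometry, nilpotent orbits, and exceptional quotients}, Ann.\ Global Anal.\ Geom.\ {\bf 21} (2002).
\bibitem[CS]{CS} D.M.J.\ Calderbank and M.A.\ Singer, {\it Toric self-dual Einstein metrics on compact orbifolds}, Duke Math.\ J.\ {\bf 133} (2006).
\bibitem[CaS]{CaS} H.\ Cassens and P.\ Slodowy, {\it On Kleinian singularities and quivers}, in: Singularities, Progr.\ Math.\ {\bf 162}, Birkh\"auser, 1998.
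\bibitem[CB]{CB} W.\ Crawley-Boevey, {\it Geometry of the moment map for representations of quivers}, Compositio Math.\ {\bf 126} (2001).
\bibitem[GL]{GL} K.\ Galicki and H.B.\ Lawson, {\it Quaternionic reduction and quaternionic orbifolds}, Math.\ Ann.\ {\bf 282} (1988).
\bibitem[GN]{GN} K.\ Galicki and T.\ Nitta, {\it Non-zero scalar curvature generalizations of the ALE hyperk\"ahler metrics}, J.\ Math.\ Phys.\ {\bf 33} (1992).
\bibitem[Ha]{Ha} A.\ Haydys, {\it HyperK\"ahler and quaternionic K\"ahler manifolds with $S^1$-symmetries}, J.\ Geom.\ Phys.\ {\bf 58} (2008).
\bibitem[Hi1]{Hi1} N.J.\ Hitchin, {\it K\"ahlerian twistor spaces}, Proc.\ London Math.\ Soc.\ {\bf 43} (1981).
\bibitem[Hi2]{Hi2} N.J.\ Hitchin, {\it A new family of Einstein metrics}, in: Manifolds and geometry (Pisa, 1993), Cambridge University Press, 1996.
\bibitem[HLW]{HLW} Z.\ Hu, K.\ Liu and X.\ Wan, {\it Transverse rational curves and the LeBrun--Salamon conjecture}, arXiv:2610.10410.
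\bibitem[Kr]{Kr} P.B.\ Kronheimer, {\it The construction of ALE spaces as hyper-K\"ahler quotients}, J.\ Differential Geom.\ {\bf 29} (1989).
\bibitem[KN]{KN} P.B.\ Kronheimer and H.\ Nakajima, {\it Yang--Mills instantons on ALE gravitational instantons}, Math.\ Ann.\ {\bf 288} (1990).
\bibitem[LT]{LT} C.\ Li and G.\ Tian, {\it Orbifold regularity of weak K\"ahler--Einstein metrics}, Contemp.\ Math.\ {\bf 735} (2019).
\bibitem[Ma]{Ma} M.\ Mayrand, {\it Stratification of singular hyperk\"ahler quotients}, Complex Manifolds {\bf 9} (2022).
\bibitem[Na]{Na} Y.\ Namikawa, {\it Towards a characterization of toric hyperk\"ahler varieties among symplectic singularities II}, arXiv:2603.27454.
\bibitem[Od]{Od} Y.\ Odaka, {\it Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.
\bibitem[OA]{OA} OpenAI, {\it Contact Fano manifolds and the LeBrun--Salamon conjecture}, preprint, September 2026, github.com/openai/math.
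\bibitem[Sl]{Sl} P.\ Slodowy, {\it Simple singularities and simple algebraic groups}, Lecture Notes in Math.\ {\bf 815}, Springer, 1980.
\bibitem[Sn]{Sn} D.M.\ Snow, {\it Reductive group actions on Stein spaces}, Math.\ Ann.\ {\bf 259} (1982).
\bibitem[Sw]{Sw} A.\ Swann, {\it HyperK\"ahler and quaternionic K\"ahler geometry}, Math.\ Ann.\ {\bf 289} (1991).
\end{thebibliography}

\end{document}
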